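\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title[Unbounded surfaces with constant nonlocal mean curvature]
{Unbounded surfaces with constant nonlocal mean curvature: symmetry without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

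\begin{abstract}
We prove two results on unbounded sets of $\R^N$ whose nonlocal mean curvature of order $\alpha\in(0,1)$ is a nonzero constant. The first one takes the nonlocal Alexandrov theorem beyond the compact case. In $\R^2$ and $\R^3$, such a set is bounded by two symmetric graphs as soon as it lies in a half-space. In every dimension, it is a set of revolution if it lies in a cylinder, and a ball if it lies in a half-cylinder. These are nonlocal versions of theorems of Korevaar, Kusner, and Solomon and of Meeks. The second result is that Delaunay's theorem fails: surfaces of revolution with constant nonlocal mean curvature need not be periodic. In $\R^3$, for every $n$ and for $\alpha$ close to $1$, we construct connected embedded examples, contained in a cylinder, whose necks follow an arbitrary bi-infinite sequence of $n$ different sizes.
\end{abstract}

\maketitle

\section{Introduction and main results}

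Fix $\alpha\in(0,1)$ and $N\ge2$. Consider an open set $E\subset\R^N$ with $C^2$ boundary, that is, one which locally is the region on one side of a $C^2$ graph. Its nonlocal mean curvature (NMC) at $x\in\partial E$ is
\begin{equation}\label{defH}
H_E(x)=-PV\int_{\R^N}\tau_E(y)\,|x-y|^{-(N+\alpha)}\,dy,\qquad \tau_E:=1_E-1_{E^c}.
\end{equation}
We call $E$ a \emph{CNMC set} if $\partial E\neq\varnothing$ and $H_E$ is a nonzero constant. We do not require $E$ to be connected, and we impose no uniform bound on the curvatures of $\partial E$. When the area of $\partial E$ grows at most like that of a hyperplane, the divergence theorem turns \eqref{defH} into
\begin{equation}\label{geom}
H_E(x)=\frac2\alpha\int_{\partial E}\frac{(y-x)\cdot\nu(y)}{|x-y|^{N+\alpha}}\,dS(y),
\end{equation}
with $\nu$ the exterior unit normal.

The NMC is the first variation of the fractional perimeter of Caffarelli, Roquejoffre, and Savin \cite{CRS}. The study of CNMC sets began with the papers of Cabr\'e, Fall, Sol\`a-Morales, and Weth \cite{CFSW} and of Ciraolo, Figalli, Maggi, and Novaga \cite{CFMN}. Both prove, by moving planes, the analogue of Alexandrov's theorem \cite{A62}: bounded CNMC sets are balls. The paper \cite{CFSW} also contains the first nontrivial unbounded examples, which are periodic bands in the plane. Cabr\'e, Fall, and Weth then constructed periodic cylinders in $\R^N$ \cite{CFW1} and lattices of near-spheres \cite{CFW2}, and Minlend, Niang, and Thiam \cite{MNT} found multiply periodic slabs. Variational constructions are due to D\'avila, del Pino, Dipierro, and Valdinoci \cite{DDDV}, for a related functional, and to Cabr\'e, Csat\'o, and Mas \cite{CCM}; see also \cite{AB,Bru}. In all these works periodicity is imposed from the start. To our knowledge, no structure theorem for unbounded CNMC sets is available.

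The classical theory suggests what such a theorem should say. Korevaar, Kusner, and Solomon \cite{KKS} proved that a connected, properly embedded surface of $\R^3$ with constant mean curvature which lies in a solid cylinder is a surface of revolution. Meeks \cite{Meeks} had shown that there are no examples with finite topology and only one end. Finally, by Delaunay's theorem \cite{Del}, a surface of revolution with nonzero constant mean curvature is a sphere or is periodic. In this article we determine how much of this picture survives for the NMC. The symmetry does, and so does the absence of examples in a half-cylinder. The periodicity does not.

Our first result is of Alexandrov type.

\begin{theorem}\label{thm:sym}
Let $\alpha\in(0,1)$ and let $E$ be a CNMC set contained in the half-space $\{x_N>0\}$. If $N\ge4$, assume also that $|E\cap B_R|\le CR^2$ for some $C$ and all $R\ge1$. Then
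$$
E=\{(y,t)\in\R^{N-1}\times\R:\ |t-m_0|<u(y)\}
$$
for some $m_0>0$ and some function $u:\R^{N-1}\to[0,m_0]$.
\end{theorem}

\begin{corollary}\label{cor:cyl}
Let $N\ge2$, $\alpha\in(0,1)$, and let $E$ be a CNMC set contained in a solid cylinder $\{(y,t):|y|<R_0\}$. Then $E=\{(y,t):|y-y_0|<u(t)\}$ for some $y_0\in\R^{N-1}$ and some function $u\ge0$. If in addition $t$ is bounded above or below on $E$, then $E$ is a ball.
\end{corollary}

The case of zero NMC, which we have excluded, is covered by the half-space theorem of Cozzi and Thompson \cite{CT}: a smooth set with zero NMC contained in a half-space is itself a half-space.

In our setting a moving plane may have its first contact at infinity, where nothing is known about $\partial E$. We work instead with the vertical chords of $E$. The equation says that the height of the midpoint of a chord is a harmonic function for a symmetric kernel on the space of chords, and we prove a Liouville theorem for this kernel. Letting each chord slide along its own line is the idea behind continuous Steiner symmetrization, which was used to prove symmetry of critical points by Brock \cite{Brock} and by Carrillo, Hittmeir, Volzone, and Yao \cite{CHVY}. What allows us to do without hypotheses at infinity when $N\le3$ is an a priori bound for the fractional perimeter in slabs, Proposition~\ref{prop:energy} below.

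By Corollary~\ref{cor:cyl}, classifying the CNMC sets contained in a cylinder amounts to Delaunay's problem. Our second result shows that its answer is very different from the classical one, even for $\alpha$ arbitrarily close to $1$.

\begin{theorem}\label{thm:chaos}
For every integer $n\ge2$ there exists $\alpha_n\in(0,1)$ with the following property. For each $\alpha\in(\alpha_n,1)$ there are pairwise disjoint compact intervals $\Delta_1,\dots,\Delta_n\subset(0,1)$ such that, for every sequence $\sigma\in\{1,\dots,n\}^{\Z}$, there is a $C^2$ function $u_\sigma:\R\to(0,2)$ for which
$$
E_\sigma=\{(x',x_3)\in\R^2\times\R:\ |x'|<u_\sigma(x_3)\}
$$
has constant nonlocal mean curvature $\frac{2\pi}{\alpha(1-\alpha)}$, and whose local minimum points form a sequence $(z_j)_{j\in\Z}$ with
$$
1<z_{j+1}-z_j<3\qquad\text{and}\qquad u_\sigma(z_j)\in\Delta_{\sigma_j}\qquad\text{for all }j\in\Z.
$$
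If $\sigma$ is periodic, then $u_\sigma$ can be chosen periodic.
\end{theorem}

Each $\partial E_\sigma$ is a properly embedded annulus of revolution, from which $\sigma$ can be read off up to a shift and a reflection. Hence, for a fixed value of the NMC, there is a continuum of mutually noncongruent surfaces of revolution which are not periodic. If $\sigma$ is not eventually periodic, the corresponding end is not asymptotic to any periodic surface of revolution. Thus the theorem of \cite{KKS} that embedded annular ends converge to Delaunay surfaces also fails for the NMC. Even among periodic surfaces, the number of those with $k$ necks per period grows at least like $n^k/(2k)$, whereas all the necks of an unduloid are equal.

Theorem~\ref{thm:chaos} is restricted to $\R^3$ and to $\alpha$ close to $1$. We do not know whether nonperiodic examples exist for every $\alpha$, nor whether the growth condition in Theorem~\ref{thm:sym} is needed.

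Our surfaces are close to a chain of tangent unit spheres joined by small catenoidal necks, as in the constructions of Kapouleas \cite{Kap}. The force transmitted along the chain, or flux, must be the same at every neck. In the classical case this flux \cite{KKS} determines the size of the neck. For the NMC, the two nearly parallel sheets around a neck also attract each other. This effect was found by D\'avila, del Pino, and Wei \cite{DDW} in their construction of the fractional catenoid, where it leads to an equation of the form $\Delta g=1/g$ for the distance between the sheets. Here the equation is $\Delta g=2+1/g$. We show that, for necks of radius comparable to $(1-\alpha)/|\log(1-\alpha)|$, the attraction dominates the flux and is an \emph{oscillating} function of the radius. The oscillation is of the kind discovered by Joseph and Lundgren \cite{JL} for semilinear equations. Necks of different sizes can therefore carry the same flux, and we join them in any order with the Schauder--Tychonoff theorem. The argument does not use the linearization of the NMC.

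Theorem~\ref{thm:sym} and its corollary are proved in section~2, using an estimate which is established in section~3. The remaining sections deal with Theorem~\ref{thm:chaos} and are independent of the previous ones. Section~4 sets up the fixed point problem and solves it, section~5 studies the differential equations for the profile, and section~6 contains the expansions of the NMC and of the flux.

\section{The chord argument}

In this section and the next one we write $x=(y,t)\in\R^{N-1}\times\R$, and $B'_R$ denotes a ball of $\R^{N-1}$. For $\eta\in(0,1)$ we set
$$
k(x)=|x|^{-(N+\alpha)},\qquad k_\eta(x)=(|x|^2+\eta^2)^{-\frac{N+\alpha}2},\qquad H^\eta_E=-\tau_E*k_\eta .
$$
If $\partial E$ is $C^2$, then $|\int_{B_\varrho(x)}\tau_E|\le C\varrho^{N+1}$ locally uniformly in $x\in\partial E$. Consequently
\begin{equation}\label{unif}
H^\eta_E\to H_E\quad\text{uniformly on compact subsets of $\partial E$, as }\eta\to0.
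\end{equation}
Also, $E$ is the interior of its closure. Thus an open set contained in $E$ up to a null set is contained in $E$. We put $d(x):=\dist(x,E^c)$.

The following estimates will be proved in section~3.

\begin{proposition}\label{prop:energy}
Let $E\subset\{x_N>0\}$ be a CNMC set, with $H_E\equiv h$. Then $h>0$ and
\begin{equation}\label{hardy}
\int_{E^c}k(x-x')\,dx'\ge c\,d(x)^{-\alpha}\qquad\text{for all }x\in E,
\end{equation}
where $c=c(N,\alpha)>0$. Moreover, for every $M>0$ there is $C=C(N,\alpha,h,M)$ such that
\begin{equation}\label{slab}
\int_{E\cap(B'_1(y_0)\times(0,M))}d^{-\alpha}\,dx\le C\int_E\frac{dx}{(1+|x-(y_0,0)|)^{N+\alpha}}\qquad\text{for all }y_0\in\R^{N-1}.
\end{equation}
\end{proposition}

We first rule out epigraphs. To do so we compare two foliations of $E$, in the spirit of the nonlocal calibrations of Cabr\'e \cite{Cab}.

\begin{lemma}\label{lem:epi}
No CNMC set $E\subset\{x_N>0\}$ satisfies $E+te_N\subset E$ for all $t>0$.
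\end{lemma}

\begin{proof}
Suppose that $E=\{t>f(y)\}$ with $f:\R^{N-1}\to[0,\infty]$. Comparing $E$ with an interior tangent ball gives $h\le Cd^{-\alpha}$ in $E$. Hence $d_*:=\sup d$ is finite.

Fix $x\in E$, write $d=d(x)$, and let $p=x+v$ be a nearest point of $\partial E$. The set $E_x:=\{x':d(x')>d\}$ satisfies $E_x+v\subset E$. We claim that $Z:=E\setminus(E_x+v)$ contains a ball of radius $d/4$ inside $B_{4d_*}(p)$. Let $B^i$ be the ball with center $x-iv$ and radius $(1+i/2)d$, so that $B^0\subset E$. Assume that $B^i\subset E$ and that $Z\cap B^i$ contains no ball of radius $d/4$. If $q\in B^{i+1}+v$, then $B^i\cap B_d(q)$ contains a ball of radius $d/4$, and hence a point $x'\in E_x+v$. Therefore $q-v\in B_d(x'-v)\subset E$, which shows that $B^{i+1}\subset E$. Since $B^i\subset E$ forces $(1+i/2)d\le d_*$, and then $B^i\subset B_{4d_*}(p)$, the claim follows.

Let $\va(x):=t-f(y)$. The level sets of $\va$ and $d$ in $E$ are null. For $\psi\in\{\va,d\}$ and $x\in E$, the quantity
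$$
A_\psi(x):=\int_{E^c}k_\eta(x-x')\,dx'+\int_E\sign\big(\psi(x)-\psi(x')\big)\,k_\eta(x-x')\,dx'
$$
is therefore the value at $x$ of $H^\eta$ for the set $\{x'\in E:\psi(x')>\psi(x)\}$. By translation invariance and the claim,
\begin{equation}\label{twofol}
A_\va(x)=H^\eta_E(y,f(y)),\qquad A_d(x)=H_E^\eta(p)+2\int_Zk_\eta(p-x')\,dx'\ge H^\eta_E(p)+c\,d(x)^N .
\end{equation}

For $R\ge1$, the function $\zeta_R(x)=(1+|x|/R)^{-N-\alpha}$ satisfies
$$
\int_{\R^N}|\zeta_R(x)-\zeta_R(x')|\,k(x-x')\,dx'\le CR^{-\alpha}\zeta_R(x).
$$
To see this, scale to $R=1$ and split the integral at $|x-x'|=(1+|x|)/2$. Let $\zeta=(\zeta_R-\lambda)_+$ with $\lambda>0$. The second integrand in $A_\psi$ is antisymmetric, and thus
$$
\Big|\int_E\zeta A_\psi\,dx-\int_E\int_{E^c}\zeta(x)k_\eta(x-x')\,dx'dx\Big|\le CR^{-\alpha}\int_E\zeta_R\qquad\text{for }\psi\in\{\va,d\}.
$$
We let $\eta\to0$ and then $\lambda\to0$. From \eqref{unif}, \eqref{hardy}, and \eqref{twofol} we obtain
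$$
\int_E\zeta_R\,d^{-\alpha}\le C\int_E\zeta_R\qquad\text{and}\qquad\int_E\zeta_R\,d^{N}\le CR^{-\alpha}\int_E\zeta_R .
$$
Since $1\le(\varrho/d)^\alpha+(d/\varrho)^N$, this gives $1\le C\varrho^\alpha+C\varrho^{-N}R^{-\alpha}$ for all $\varrho>0$ and $R\ge1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
A \emph{chord} over $y$ is a connected component $I=\{y\}\times(a,b)$ of $E\cap(\{y\}\times\R)$. We denote by $m=(a+b)/2$ the height of its midpoint and by $\ell=(b-a)/2$ its half-length. Both are $+\infty$ if $I$ is a half-line. Primes will refer to a second chord $I'$. On the set $\cC$ of chords we use the measure $dI$ obtained by summing over the chords over $y$ and then integrating in $y$.

If almost every chord were a half-line, we would have $E+te_N\subset E$ for $t>0$, against Lemma~\ref{lem:epi}. We can thus fix $M$ such that $\cC_M:=\{I:m<M\}$ has positive measure. The chords of $\cC_M$ lie in $\{0<t<2M\}$ and have their endpoints on $\partial E$. By the area formula, those over a bounded set form a set of finite measure.

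\smallskip
\emph{Step 1: the equation for the midpoints.} For a bounded chord $I$ and any chord $I'$, let
$$
g(s):=k_\eta(y-y',s-\ell)-k_\eta(y-y',s+\ell),\qquad G_\eta(I,I'):=-\int_{a'-m}^{b'-m}g(s)\,ds .
$$
Then $\int_\cC|G_\eta(I,I')|\,dI'\le2\|k_\eta\|_{L^1}$ and
\begin{equation}\label{harm}
H^\eta_E(y,b)-H^\eta_E(y,a)=2\int_\cC G_\eta(I,I')\,dI' .
\end{equation}
The function $g$ is odd, and positive for $s>0$. Hence $G_\eta(I,I')$ has the same sign as $m-m'$, also if $m'=\infty$. This remains true for $\eta=0$ if $y\ne y'$. When both chords are bounded, $G_\eta(I,I')=-\int_I\int_{I'}\partial_Nk_\eta(x-x')$ is antisymmetric. We may then write
$$
G_\eta(I,I')=K_\eta(I,I')\,(m-m')
$$
with $K_\eta\ge0$ symmetric, setting $K_\eta=0$ if $m=m'$.

\smallskip
\emph{Step 2: the second moments of the kernel.} Fix a bounded chord $I$ and $y'\ne y$. Put $\rho=|y-y'|$ and $\rho_\eta=(\rho^2+\eta^2)^{1/2}$. We can estimate the two terms of $g$ separately, or their difference by the mean value theorem. This gives
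$$
\rho_\eta\|g'\|_{L^\infty}+\|g\|_{L^\infty}+\rho_\eta^{-1}\|g\|_{L^1}\le C\rho^{-N-\alpha}\min\{1,\ell/\rho\}.
$$
At most one bounded chord $I'$ over $y'$ has $|m-m'|<\ell'$. For it, $K_\eta\le2\|g\|_{L^\infty}$, because $g$ is odd. For the others, $|s|\le2|m-m'|$ on the interval of integration, and hence $K_\eta\le2\int_{a'-m}^{b'-m}g(s)s^{-1}ds$. These intervals are disjoint. Splitting the resulting integral at $|s|=\rho_\eta$, we find
$$
\sum_{I'\text{ over }y'}K_\eta(I,I')\le2\|g\|_{L^\infty}+2\int_\R\frac{g(s)}s\,ds\le C\rho^{-N-\alpha}\min\{1,\ell/\rho\}.
$$
Therefore
\begin{equation}\label{moment}
\int_{\cC_M}K_\eta(I,I')\,|y-y'|^2\,dI'\le C\int_0^\infty\rho^{-\alpha}\min\{1,\ell/\rho\}\,d\rho\le C\ell^{1-\alpha}.
\end{equation}

Since $d\le\ell$ on $I$, we have $\ell^{1-\alpha}\le\int_Id^{-\alpha}dt$. Integrating \eqref{slab}, with $2M$ in place of $M$, over $y_0\in B'_{R+1}$, we deduce that
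\begin{equation}\label{quad}
\int_{\cC_M\cap\{|y|<R\}}\ell^{1-\alpha}\,dI\le CR^2\qquad\text{for }R\ge1.
\end{equation}
Indeed, the integral of the right hand side of \eqref{slab} is at most $CR^{N-1}$, which suffices if $N\le3$. It is also at most $C|E\cap B_{4R}|+CR^{N-1}\int_{E\setminus B_{4R}}k$, which suffices under the growth assumption.

\smallskip
\emph{Step 3: the Liouville argument.} Let $v:=M-m>0$ on $\cC_M$, and for $R\ge2$ let
$$
\zeta(y):=\min\big\{1,(2-\log|y|/\log R)_+\big\}.
$$
We multiply \eqref{harm} by $\zeta^2v$ and integrate over $\cC_M$. By \eqref{unif}, the left hand side tends to $0$ with $\eta$. On $\cC_M\times\cC_M$ we symmetrize, using
$$
(v-v')(\zeta^2v-\zeta'^2v')=(\zeta v-\zeta'v')^2-vv'(\zeta-\zeta')^2 .
$$
As $G_\eta<0$ on $\cC_M\times(\cC\setminus\cC_M)$, we arrive at
$$
\iint_{\cC_M^2}K_\eta(\zeta v-\zeta'v')^2+2\int_{\cC_M}\int_{\cC\setminus\cC_M}|G_\eta|\,\zeta^2v=\iint_{\cC_M^2}K_\eta\,vv'(\zeta-\zeta')^2+o(1).
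$$
By symmetry, it is enough to estimate the last integral where $|y|\le|y'|$. There, $\zeta=\zeta'$ unless $|y|<R^2$, and $|\zeta-\zeta'|\le|y-y'|/(\max\{|y|,R\}\log R)$. By \eqref{moment}, \eqref{quad}, and a dyadic decomposition, the integral is at most
$$
\frac{CM^2}{(\log R)^2}\int_{\cC_M\cap\{|y|<R^2\}}\frac{\ell^{1-\alpha}}{\max\{|y|,R\}^2}\,dI\le\frac C{\log R}.
$$
We let $\eta\to0$ and then $R\to\infty$. Fatou's lemma gives
$$
\iint_{\cC_M^2}G_0(I,I')(m-m')+2\int_{\cC_M}\int_{\cC\setminus\cC_M}|G_0(I,I')|\,v=0 .
$$
By the sign property in Step~1, $\cC\setminus\cC_M$ is null and $m$ equals a constant $m_0$ almost everywhere. Consequently the open set
$$
\{(y,t):|t-m_0|<|t'-m_0|\text{ for some }(y,t')\in E\},
$$
which contains $E$, differs from $E$ by a null set. It is therefore equal to $E$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyl}]
The volume of $E$ grows at most linearly, so Theorem~\ref{thm:sym} applies in every direction $e\perp e_N$. Thus $E$ is symmetric about a hyperplane orthogonal to $e$, and it meets the lines parallel to $e$ in intervals. All these hyperplanes contain the barycenter of $E\cap\{|t|<T\}$, for a fixed large $T$, and hence the vertical line through it. The first statement follows. If $t$ is bounded on one side, Theorem~\ref{thm:sym} in the vertical direction shows that $E$ is bounded. The same argument then applies to all directions, and $E$ is a ball.
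\end{proof}

\section{An energy estimate in slabs. Proof of Proposition~\ref{prop:energy}}

Take a ball of radius $R$ in $\{x_N<0\}$, below a point of $E$, and move it upwards until it touches $\partial E$. Comparison at the contact point gives $h\ge-CR^{-\alpha}$. Since $R$ is arbitrary and $h\ne0$, we have $h>0$.

Inequality \eqref{hardy} follows by applying the next lemma, with $r=d(x)$, at a boundary point nearest to $x$. Density estimates of this kind are due to Kwa\'snicki and Thompson \cite{KT}, in much greater generality. We include a short proof for our case.

\begin{lemma}\label{lem:dens}
If $\partial E$ is $C^2$ and $H_E\ge0$, then $|B_r(p)\setminus E|\ge c(N,\alpha)\,r^N$ for all $p\in\partial E$ and $r>0$.
\end{lemma}

\begin{proof}
We may take $p=0$ and $r=1$. Let $\vartheta,\kappa\in(0,1)$. If $|B_1\setminus E|$ is small enough in terms of $\kappa$, the weak type maximal inequality provides $x\in E\cap B_{1/4}$ with
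$$
|(B_1\cap B_\varrho(x))\setminus E|\le\kappa\varrho^N\qquad\text{for all }\varrho>0.
$$
Let $q\in\partial E$ be nearest to $x$, and $d=|x-q|<1/4$. For $\vartheta d\le\varrho\le1/2$ we have $|B_\varrho(q)\setminus E|\le\kappa(2\varrho/\vartheta)^N\le|B_\varrho|/4$, provided $\kappa$ is small in terms of $\vartheta$. For $\varrho<\vartheta d$, the inclusion $B_d(x)\subset E$ gives $|B_\varrho(q)\setminus E|-|B_\varrho(q)\cap E|\le C\varrho^{N+1}/d$. Hence
$$
H_E(q)=(N+\alpha)\int_0^\infty\frac{|B_\varrho(q)\setminus E|-|B_\varrho(q)\cap E|}{\varrho^{N+\alpha+1}}\,d\varrho\le Cd^{-\alpha}-c\,(\vartheta d)^{-\alpha}+C .
$$
This is negative if $\vartheta=\vartheta(N,\alpha)$ is small, a contradiction.
\end{proof}

The second ingredient is that stretching a function in one direction increases its fractional energy at a definite rate. We write $\omega=(x-x')/|x-x'|$, and $[v]^2=\iint(v(x)-v(x'))^2k(x-x')$.

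\begin{lemma}\label{lem:stretch}
If $v\in L^2(\R^N)$ and $[v]<\infty$, then
$$
\iint(v(x)-v(x'))^2\,k(x-x')\,\big(2-(N+\alpha)\omega_N^2\big)\,dx\,dx'\ge(1-\alpha)[v]^2 .
$$
\end{lemma}

\begin{proof}
By a change of variables, the left hand side is the derivative at $\lambda=1$ of $[v_\lambda]^2$, where $v_\lambda(y,t)=v(y,t/\lambda)$. By Plancherel's identity,
$$
[v_\lambda]^2=C\lambda\int(|\xi'|^2+\xi_N^2/\lambda^2)^{\alpha/2}|\hat v|^2\,d\xi .
$$
The derivative is thus $C\int(1-\alpha\xi_N^2/|\xi|^2)|\xi|^\alpha|\hat v|^2\ge(1-\alpha)[v]^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy} (completed)]
We prove \eqref{slab}, and we may assume $y_0=0$. For $X\in C^2_c(\R^N;\R^N)$ we have the first variation formula
\begin{equation}\label{firstvar}
\int_E\int_{E^c}k(x-x')\,b(x,x')\,dx'dx=\int_{\partial E}H_E\,X\cdot\nu\,dS=h\int_E\dive X,
\end{equation}
where
$$
b(x,x')=\dive X(x)+\dive X(x')-(N+\alpha)\,\omega\cdot\frac{X(x)-X(x')}{|x-x'|}.
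$$
It is obtained by integrating $\dive_x(k_\eta X(x))+\dive_{x'}(k_\eta X(x'))$ over $E\times E^c$ and letting $\eta\to0$.

Let $\gamma\in(0,1/2)$, and let $\chi(t)$ be smooth, with $\chi=1$ for $t\ge-1$ and $\chi=0$ for $t\le-2$. We choose
$$
w=\chi(t)\,(M+1-t-\gamma|y|^2)_+,\qquad X=-\tfrac13\chi(t)\,(M+1-t-\gamma|y|^2)_+^3\,e_N .
$$
In $E$ we have $\nabla X_N=w^2(2\gamma y,1)$, and $\gamma|y|\le\sqrt{\gamma(M+1)}$ where $w\neq0$. Let $B$ be a ball containing the supports of $w$ and $X$, and put
$$
\mu(x,x')=\min\{1,|x-x'|\}\,\big(1_B(x)+1_B(x')\big).
$$
Taylor's formula gives, for $x\in E$ and all $x'$,
$$
b(x,x')\ge w(x)^2q(\omega)-C\mu(x,x'),\qquad q(\omega):=2-(N+\alpha)\omega_N^2-C_1\sqrt\gamma,
$$
with $C_1$ independent of $\gamma$. We fix $\gamma$ so that $C_1\sqrt\gamma\le(1-\alpha)/2$.

The function $v=w1_E$ is bounded, compactly supported, and of bounded variation, so $[v]<\infty$. We have $(v(x)-v(x'))^2=w(x)^2$ on $E\times E^c$, and $(v(x)-v(x'))^2\le C\mu$ on $E\times E$. By Lemma~\ref{lem:stretch} and \eqref{firstvar},
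$$
\frac{1-\alpha}4[v]^2\le\frac12\iint(v(x)-v(x'))^2k\,q\le h\int_Ew^2+C\int_E\int_{\R^N}k\,\mu\le C\int_E\frac{dx}{(1+|x|)^{N+\alpha}} .
$$
Finally, $[v]^2\ge c\int_Ew^2d^{-\alpha}$ by \eqref{hardy}, and $w\ge1/2$ in $B_1'\times(0,M)$.
\end{proof}

\section{Nonperiodic CNMC surfaces in $\R^3$}

Here we reduce Theorem~\ref{thm:chaos} to four statements, which are proved in sections 5 and~6. From now on $N=3$, $x=(x',x_3)$, $r=|x'|$, and
$$
\eps:=1-\alpha\in(0,1/10),\qquad L:=|\log\eps| .
$$
For $\Sigma=\partial E$ we normalize \eqref{geom} as
\begin{equation}\label{normH}
\cH(x):=\frac{\alpha\eps}\pi H_E(x)=\frac{2\eps}\pi\int_\Sigma\frac{(y-x)\cdot\nu(y)}{|x-y|^{3+\alpha}}\,dS(y),
\end{equation}
so that the equation to be solved is $\cH=2$.

The construction is guided by the following approximation. If the meridian of a surface of revolution makes an angle $\theta$ with the axis, the sum of its principal curvatures is $r^{-1}\frac{d}{dr}(r\cos\theta)$. Up to small errors, $\cH$ equals this quantity minus $2\eps/D$, where $D$ is the distance to a nearly parallel sheet. In the variables $r=\sqrt\eps\rho$ and $D=2\eps g$, one is led to
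\begin{equation}\label{limit}
(\rho g')'=2\rho+\frac\rho g\quad\text{for }\rho>0,\qquad g(0)=a>0,\quad g'(0)=0 .
\end{equation}

\begin{lemma}\label{lem:B}
Problem \eqref{limit} has a unique solution $g_a$, and
$$
B(a):=\lim_{\rho\to\infty}\Big(\int_0^\rho\frac{s\,ds}{g_a(s)}-2\log\rho\Big)
$$
exists, locally uniformly in $a>0$, and is continuous. For every $n$ there are $b\in\R$ and disjoint compact intervals $I_1,\dots,I_n\subset(0,1]$ such that $B-b$ is positive at one endpoint of each $I_i$ and negative at the other.
\end{lemma}

We fix $n$, $b$, and these intervals. We also fix $\psi\in C_c^\infty((1/2,3/4))$ with $\psi\ge0$ and $\int\psi=1$. For a constant $\Lambda\ge1$, to be chosen later, let
$$
\cF:=\{f\in L^2(0,2):|f|\le\Lambda\text{ a.e.}\},
$$
with the weak topology. A \emph{datum} is a sequence $(a_j,f_j^+,f_j^-)_{j\in\Z}$ with $a_j\in I_1\cup\dots\cup I_n$ and $f_j^\pm\in\cF$. With the product topology, the set of data is compact and metrizable.

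The following convention is important. \emph{The constants $C,c>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $I_1,\dots,I_n$ and $\psi$, and not on $\Lambda$.} On the other hand, the smallness required of $\eps$, and the rate of the terms $o(1)$ as $\eps\to0$, may depend on $\Lambda$. Everything is uniform with respect to the datum and to $j$.

We now associate a surface to each datum. Its $j$-th neck will have radius
$$
\delta_j:=2\eps a_j/L .
$$
Omitting the index $j$, we solve for $r\ge\delta$ the system
\begin{equation}\label{system}
\begin{aligned}
(rq_\pm)'&=2r+W+\eps f^\pm+\mu^\pm\psi, &\qquad q_\pm(\delta)&=1,\\
w_\pm'&=q_\pm\big/\sqrt{1-q_\pm^2}, & w_\pm(\delta)&=0,
\end{aligned}
\end{equation}
where
$$
D:=w_++w_-,\qquad W(r):=\frac{2\eps r}{\max\{D(r),\delta\}}\quad\text{if }r\le\tfrac12,\qquad W(r):=0\quad\text{if }r>\tfrac12 .
$$
We take $\mu_j^+=0$, and we let $R_j$ be the first radius beyond $\delta_j$ at which $q_{j,+}=1$. We then determine the number $\mu_{j+1}^-$ by the linear condition $q_{j+1,-}(R_j)=1$. Setting $z_0=0$ and $z_{j+1}=z_j+w_{j,+}(R_j)+w_{j+1,-}(R_j)$, we define the \emph{sheets}
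\begin{align*}
S_j^+&=\{(x',z_j+w_{j,+}(r)):\ \delta_j\le r\le R_j\},\\
S_j^-&=\{(x',z_j-w_{j,-}(r)):\ \delta_j\le r\le R_{j-1}\}.
\end{align*}
Thus $S_j^-$ and $S_j^+$ meet along the $j$-th \emph{neck}, while $S_j^+$ and $S_{j+1}^-$ meet along an \emph{equator}. Their union is a surface $\Sigma=\{r=u(x_3)\}$, and the local minima of $u$ are the points $z_j$, with $u(z_j)=\delta_j$.

We parametrize the meridian of $\Sigma$ as $(r(t),z(t))$, $t\in\R$, with $z(0)=0$ and
\begin{equation}\label{param}
\dot r=r\sin\theta,\qquad\dot z=r\cos\theta,\qquad|\theta|<\pi/2 .
\end{equation}
In this parameter, necks and spheres both have size of order one. On $S_j^\pm$ we have $\cos\theta=q_{j,\pm}(r)$. We regard $W$, $f$, and $\mu\psi$ as functions of $t$, by giving them on each sheet the values that they have in \eqref{system}. The angle $\theta$ is continuous, since it vanishes at necks and equators. Differentiating $r\cos\theta$ we find
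\begin{equation}\label{theta}
\dot\theta=\cos\theta-2r-W-\eps f-\mu\psi\qquad\text{a.e. in }\R .
\end{equation}

\begin{lemma}\label{lem:surf}
For small $\eps$, the surface $\Sigma$ is well defined for every datum. It satisfies $|\dot\theta|\le4$, and $r\cos\theta\ge\delta_j/2$ on $S_j^\pm$. Moreover:

\noindent{\rm i)} For $\delta\le r\le\eps^{3/4}$, we have $q_\pm=(1+o(1))\,\delta/r$ and $w_\pm=(1+o(1))\,\delta\arccosh(r/\delta)$.

\noindent{\rm ii)} For $2\delta\le r\le1/2$,
$$
w_\pm\asymp\delta\log(r/\delta)+r^2,\qquad0<w_\pm'\le CD/r,\qquad c\sqrt\eps\,r\le D\le Cr .
$$

\noindent{\rm iii)} We have $\mu_j^-=o(1)$ and $R_j=1+o(1)$, and every sheet has height $1+o(1)$. As $\eps\to0$, $\Sigma-z_je_3$ converges to the union of the unit spheres centered at $(2i+1)e_3$, $i\in\Z$, in $C^1$ on compact sets away from the axis.

\noindent{\rm iv)} For each fixed $r_0\in(0,1/4]$,
$$
\int_{4\delta}^{r_0}\frac{2r}{D}\,dr=B(a)+L+2\log r_0+O(r_0^2)+o(1).
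$$

\noindent{\rm v)} For fixed $\eps$, if a sequence of data converges, then so do $R_j$, $\mu_j^-$, and the values of $q_\pm$, $w_\pm$, and $t$ at each interior radius of each sheet. The functions $\theta(t)$ converge locally uniformly.
\end{lemma}

In particular, $\Sigma$ is of class $C^{1,1}$, and \eqref{normH} defines a function $\cH(t)$. The next proposition says that its principal part is the convolution of $\dot\theta$ with an approximate identity, whose inverse is close to the identity on Lipschitz functions.

\begin{proposition}\label{prop:exp}
There are $J,\kappa\in L^1(\R)$, depending only on $\eps$, with $\|\kappa\|_{L^1}\le C\eps$ and such that the following holds for small $\eps$.

\noindent{\rm i)} For every bounded Lipschitz function $\Psi$, the continuous function $T\Psi:=\Psi+\kappa*(\Psi+\dot\Psi)$ satisfies $J*T\Psi=\Psi$.

\noindent{\rm ii)} For every datum, $A:=r^\alpha\cH+J*\dot\theta$ is a Lipschitz function of $t$, and
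$$
|A-\cos\theta+W|\le C\eps,\qquad|\dot A|\le C .
$$
For fixed $\eps$ and $t$, the number $A(t)$ depends continuously on the datum.
\end{proposition}

The last ingredient is a conservation law. It allows us to remove the multipliers $\mu_j^-$.

\begin{proposition}\label{prop:flux}
For small $\eps$ there are continuous functions $F_j$ of the datum, with $F_j$ depending only on $\Sigma-z_je_3$, such that
\begin{equation}\label{cons}
\int_{S_j^+\cup S_{j+1}^-}(\cH-2)\,\nu_3\,dS=\eps\,(F_j-F_{j+1}).
\end{equation}
In addition, for some number $F^*$ which depends on $\eps$ but not on $j$ or on the datum,
\begin{equation}\label{fluxas}
F_j=F^*+2\pi\big(B(a_j)-b\big)+o(1).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
Given $\sigma$, let $X$ be the set of data with $a_j\in I_{\sigma_j}$ for all $j$. It is a compact convex subset of a locally convex space. We define a map $(a_j,f_j^\pm)\mapsto(\tilde a_j,\tilde f_j^\pm)$ on $X$ as follows.

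Let $\chi_j=\pm1$ be the sign of $B-b$ at the right endpoint of $I_{\sigma_j}$. We take as $\tilde a_j$ the point of $I_{\sigma_j}$ closest to $a_j-\chi_j(F_j-F^*)$. Next we put
\begin{equation}\label{update}
\Psi:=A-2r^\alpha-\mu\psi,\qquad\eps\tilde f:=\cos\theta-2r-W-\mu\psi-T\Psi .
\end{equation}
We define $\tilde f_j^\pm$ as the restriction of $\tilde f$ to $S_j^\pm$, viewed as a function of $r$ and extended by zero to $(0,2)$.

By Proposition~\ref{prop:exp} and Lemma~\ref{lem:surf}, $|\Psi|+|\dot\Psi|\le C$. Hence $|T\Psi-\Psi|\le C\eps$. Since also $|r^\alpha-r|\le C\eps$ for $0<r<2$, we obtain
$$
\eps|\tilde f|\le|\cos\theta-W-A|+2|r^\alpha-r|+|\Psi-T\Psi|\le C_0\,\eps ,
$$
with $C_0\ge1$ independent of $\Lambda$. We choose $\Lambda=C_0$ and then $\eps$ small, independently of $\sigma$. The map now sends $X$ into itself.

It is also continuous. Indeed, along a convergent sequence of data, the functions $\Psi$ are uniformly Lipschitz and converge pointwise. Thus $\dot\Psi$ converges weakly$^*$ in $L^\infty$, and $T\Psi$ converges locally uniformly. By Lemma~\ref{lem:surf}~v), the functions $\tilde f_j^\pm$ converge boundedly almost everywhere.

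By the Schauder--Tychonoff theorem there is a fixed point. For it, \eqref{theta} and \eqref{update} give $\dot\theta=T\Psi$. Hence $\theta\in C^1$, $u\in C^2$, and $J*\dot\theta=\Psi$. By the definition of $A$, the last equality reads
\begin{equation}\label{almost}
\cH=2+\mu\psi\,r^{-\alpha}.
\end{equation}
By \eqref{fluxas}, $\chi_j(F_j-F^*)$ is positive if $a_j$ is the right endpoint of $I_{\sigma_j}$, and negative if it is the left one. In both cases $\tilde a_j\ne a_j$. So every $a_j$ is an interior point, and $F_j=F^*$ for all $j$. Now \eqref{cons} and \eqref{almost} yield
$$
0=\int_{S_j^+\cup S_{j+1}^-}(\cH-2)\,\nu_3\,dS=2\pi\mu_{j+1}^-\int\psi(r)\,r^{1-\alpha}\,dr .
$$
Thus all the multipliers vanish and $\cH\equiv2$. The theorem follows, with $\Delta_i=(2\eps/L)I_i$. If $\sigma$ is periodic, we apply the same argument to the data in $X$ with the same period. They form a compact convex set which the map preserves.
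\end{proof}

\section{The equations for the profile. Proofs of Lemmas~\ref{lem:B} and~\ref{lem:surf}}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
Problem \eqref{limit} is equivalent to the Volterra equation
\begin{equation}\label{volt}
g(\rho)=a+\frac{\rho^2}2+\int_0^\rho\frac{s\log(\rho/s)}{g(s)}\,ds .
\end{equation}
Since $1/g$ is bounded and Lipschitz for $g\ge a$, there is a unique positive solution, and it depends continuously on $a$. Put $p_a(\rho)=\int_0^\rho s/g_a$, so that $\rho g_a'=\rho^2+p_a$. From $g_a\ge a+\rho^2/2$ we get $p_a\le\log(1+\rho^2/2a)$. Then $g_a=\rho^2/2+O(\log^2\rho)$ as $\rho\to\infty$, locally uniformly in $a$. This proves the existence and continuity of $B$.

As $g_a$ is increasing, $g_a'\ge p_a/\rho\ge\rho/(2g_a)$. Hence $g_a\ge\rho/\sqrt2$, which in turn gives $p_a\le\sqrt2\rho$. Altogether,
\begin{equation}\label{gbounds}
\max\{a,\ \rho/\sqrt2,\ \rho^2/2\}\le g_a(\rho)\le a+\sqrt2\rho+\rho^2/2 .
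\end{equation}

Let $a_0\in(0,1/2)$ and $a\in(a_0,1]$. As a function of $\tau=\log\rho$, the difference $v=g_a-g_{a_0}$ satisfies
$$
v''+Vv=0,\qquad V=\frac{\rho^2}{g_ag_{a_0}},\qquad v'=p_a-p_{a_0}.
$$
By \eqref{gbounds}, $0<V\le\min\{2,4e^{-2\tau}\}$ everywhere, and $V\ge1/9$ for $\log a\le\tau\le0$. We introduce polar coordinates by
$$
v-\tau_+v'=\varrho\cos\omega,\qquad-v'=\varrho\sin\omega,\qquad\varrho>0,\quad\omega(-\infty)=0,
$$
where $\tau_+=\max\{\tau,0\}$. A direct computation gives
$$
\omega'=\sin^2\omega+V\cos^2\omega\quad\text{for }\tau<0,\qquad\omega'=V(\cos\omega-\tau\sin\omega)^2\quad\text{for }\tau>0,
$$
and $|\varrho'/\varrho|\le(1+\tau^2)V$ for $\tau>0$. Thus, as $\tau\to+\infty$, $\varrho$ has a positive limit and $\omega$ has a limit $\Omega(a)$, which is continuous in $a$. Moreover,
\begin{equation}\label{sinus}
B(a)-B(a_0)=v'(+\infty)=-\varrho(+\infty)\sin\Omega(a).
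\end{equation}

If $a=1$, then \eqref{gbounds} shows that $v>0$ for $\rho\le1/4$, and so $\omega<\pi/2$ there. The upper bound on $V$ then bounds $\Omega(1)$ by an absolute constant. On the other hand, $\omega$ is nondecreasing and $\omega'\ge1/9$ on $(\log a,0)$. Hence $\Omega(2a_0)\ge\frac19|\log(2a_0)|$.

Therefore, if $a_0$ is small, $\Omega$ attains on $[2a_0,1]$ at least $2n$ consecutive values of $\frac\pi2+\pi\Z$ larger than $\Omega(1)$. For each of them, take the largest $a$ at which it is attained. These $2n$ points are ordered monotonically, and by \eqref{sinus} the sign of $B-B(a_0)$ alternates along them. We group them in consecutive pairs and set $b=B(a_0)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surf}]
Near $r=\delta$, any solution of \eqref{system} has $D<\delta$, so that $W$, $q_\pm$, and $w_\pm$ are given by quadratures. Afterwards, the system is locally Lipschitz in the unknowns as long as $|q_\pm|<1$. Existence and uniqueness therefore follow from the a priori bounds below. Recall that $\delta\asymp\eps/L$, and put $r_1=\eps^{3/4}$.

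\smallskip
\emph{Step 1: $\delta\le r\le r_1$.} Here $W\le2\eps r/\delta\le CLr$. Hence
$$
|rq_\pm-\delta|\le(CLr_1+\Lambda\eps)(r-\delta)=o(1)\min\{\delta,r-\delta\}.
$$
It follows that $rq_\pm=(1+o(1))\delta$ and $r-rq_\pm=(1+o(1))(r-\delta)$. Therefore $w_\pm'=(1+o(1))\delta/\sqrt{r^2-\delta^2}$. This proves i), and also
\begin{equation}\label{atr1}
w_\pm(r_1)=(1+o(1))\,\delta L/4=(1+o(1))\,\eps a/2 .
\end{equation}

\emph{Step 2: $r_1\le r\le1/2$.} Let $P(r)=\int_{r_1}^rW\ge0$. Since $\eps r\le\eps\delta^{-1/2}(\delta+r^2)$ and $\eps\delta^{-1/2}\to0$, as long as $0<q_\pm<1$ we have
\begin{equation}\label{rq}
rq_\pm=\delta+r^2+P+O(\Lambda\eps r)+o(\delta)=(1+o(1))(\delta+r^2+P).
\end{equation}
In particular $w_\pm'\ge r/2$, and by \eqref{atr1} we get $D\ge c(\eps+r^2)$. Consequently
\begin{equation}\label{Pbound}
P\le C\eps\log(1+r^2/\eps)\le C\min\{r^2,\sqrt\eps\,r\}.
\end{equation}
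Going back to \eqref{rq}, we find $q_\pm=r+o(1)$ and $q_\pm\asymp\delta/r+r$. Thus the solution exists up to $r=1/2$. Together with Step~1, we obtain $w_\pm'\asymp\delta/r+r$ on $[2\delta,1/2]$, and ii) follows by integration. For the lower bound on $D$ we use $D\ge c(\eps+r^2)$ if $r\ge r_1$, and $D\ge c\delta\ge c\sqrt\eps\,r_1$ otherwise. Note that $W\le C\sqrt\eps$ for all $r$.

\smallskip
\emph{Step 3: $r\ge1/2$.} On $[1/2,3/2]$, the first equation in \eqref{system} gives $q_+=r+o(1)$ and $q_+'=1+o(1)$. So $R_j$ is well defined and $R_j=1+o(1)$. Since $\int\psi=1$, the number $\mu_{j+1}^-$ is uniquely determined and is $o(1)$. Hence $q_{j+1,-}$ satisfies the same estimates as $q_{j,+}$. On both sheets,
$$
q=r+o(1)\qquad\text{and}\qquad1-q=(1+o(1))(R_j-r)\qquad\text{for }1/2\le r\le R_j.
$$
Thus $w'\le C(R_j-r)^{-1/2}$ is integrable. As $q=r$ corresponds to the unit sphere, iii) follows. The bound $r\cos\theta\ge\delta/2$ is contained in the previous estimates, and $|\dot\theta|\le4$ follows from \eqref{theta}.

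\smallskip
\emph{Step 4: proof of} iv). Let $G(\rho)=D(\sqrt\eps\rho)/(2\eps)$ for $\rho\ge\eps^{1/4}$. Then $G\ge c$ and $P(\sqrt\eps\rho)=\eps\int_{\eps^{1/4}}^\rho s/G$. For bounded $\rho$ we have $q_\pm=o(1)$, and hence $w_\pm'=(1+o(1))q_\pm$. We integrate \eqref{rq}, using \eqref{atr1} and
$$
\delta\log(\sqrt\eps\rho/r_1)=\eps a/2+\delta\log\rho .
$$
This gives, locally uniformly in $\rho\in(0,\infty)$,
$$
G(\rho)=(1+o(1))\Big(a+\frac{\rho^2}2+\int_{\eps^{1/4}}^\rho\frac{s\log(\rho/s)}{G(s)}\,ds\Big).
$$
By ii), $G$ and $G'$ are bounded on compact subsets of $(0,\infty)$. Take any sequence of data with $\eps\to0$ along which $a$ converges. By dominated convergence, every subsequential limit of $G$ solves \eqref{volt}. It follows that $G-g_a\to0$ locally uniformly in $(0,\infty)$, and uniformly in the datum. Since $\int_{4\delta}^{r_1}2r/D\le r_1^2/\delta=o(1)$, for each fixed $\rho_1\ge1$ we obtain
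\begin{equation}\label{inner}
\int_{4\delta}^{\sqrt\eps\rho_1}\frac{2r}D\,dr=p_a(\rho_1)+o(1).
\end{equation}

Now let $\sqrt\eps\le r=\sqrt\eps\rho\le1/4$. Distinguishing the cases $r\le1/\Lambda$ and $r>1/\Lambda$, we see that $\Lambda r\le\log(3\rho)$ if $\eps$ is small. So \eqref{rq} and \eqref{Pbound} give $|q_\pm-r|\le C\eps\log(3\rho)/r$. Let $D_0=2-2\sqrt{1-r^2}$ be the gap between two tangent unit spheres. Integrating from $r=\sqrt\eps$, we find $|D-D_0|\le C\eps\log^2(3\rho)$. Therefore
$$
\int_{\sqrt\eps\rho_1}^{r_0}\Big|\frac{2r}D-\frac{2r}{D_0}\Big|\,dr\le C\int_{\rho_1}^\infty\frac{\log^2(3\rho)}{\rho^3}\,d\rho .
$$
Since $2r/D_0=2/r+O(r)$, we also have
$$
\int_{\sqrt\eps\rho_1}^{r_0}\frac{2r}{D_0}\,dr=L+2\log r_0-2\log\rho_1+O(r_0^2).
$$
We add \eqref{inner}, and let first $\eps\to0$ and then $\rho_1\to\infty$. This proves iv).

\smallskip
\emph{Step 5: proof of} v). Fix $\eps$ and a convergent sequence of data. The primitives of $f^\pm$ converge uniformly, and the functions $q_\pm$ are uniformly Lipschitz. By Steps 1 to 3, on a sheet with radii $\delta\le r\le R$ we have $1-q_\pm\ge c_\eps\min\{r-\delta,R-r\}$. Hence $w_\pm'$ and $|dt/dr|=r^{-1}(1-q_\pm^2)^{-1/2}$ are uniformly integrable. Every subsequential limit thus solves \eqref{system}, with the matching conditions, for the limit datum. By uniqueness, the whole sequence converges. Since $\cos\theta=q_\pm$ and $|\dot\theta|\le4$, the functions $\theta$ converge locally uniformly.
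\end{proof}

\section{Expansions of the NMC and of the flux. Proofs of Propositions~\ref{prop:exp} and~\ref{prop:flux}}

We start with three properties of the surfaces $\Sigma$. The first one is the area bound
\begin{equation}\label{area}
\operatorname{Area}(\Sigma\cap B_\varrho(x))\le C\min\{\varrho^2,\varrho\}\qquad\text{for all }x\in\R^3,\ \varrho>0 .
\end{equation}
Indeed, both coordinates are monotone along the meridian of a sheet. So the parallels which meet $B_\varrho(x)$ correspond to an arc of length at most $4\varrho$, and each of them meets the ball in length at most $2\pi\varrho$. In addition, each sheet has bounded area, and the ball meets at most $C(1+\varrho)$ sheets.

The second one is only used for fixed $\eps$. Let $\va\in\R/2\pi\Z$ be the angle around the axis. Since $r$ and $\dot z$ are bounded below, the points $x,y\in\Sigma$ with coordinates $(t,\va)$ and $(\bar t,\bar\va)$ satisfy
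\begin{equation}\label{chordarc}
|x-y|\ge c_\eps\big(|t-\bar t|+|\va-\bar\va|\big),\qquad|(y-x)\cdot\nu(y)|\le C_\eps|x-y|^2 .
\end{equation}
These bounds, together with Lemma~\ref{lem:surf}~v) and dominated convergence, show that $\cH(t)$ depends continuously on the datum.

The third one describes the interaction between the two sheets at a neck.

\begin{lemma}\label{lem:sheets}
Let $x\in S_j^+$ with $4\delta_j\le r=|x'|\le1/4$, and put $D=D(r)$. Consider the annulus $\Sigma_x:=\{y\in S_j^-:r/2<|y'|<2r\}$. Then
\begin{align}
-\int_{\Sigma_x}\frac{(y-x)\cdot\nu(y)}{|x-y|^{3+\alpha}}\,dS(y)&=\frac{2\pi}{1+\alpha}D^{-\alpha}+O(r^{-\alpha}),\label{sheet1}\\
\frac1{|\nu_3(x)|}\int_{\Sigma_x}\frac{\nu(x)\cdot\nu(y)\,(y_3-x_3)}{|x-y|^{3+\alpha}}\,dS(y)&=\frac{2\pi}{1+\alpha}D^{-\alpha}+O(r^{-\alpha}),\label{sheet2}
\end{align}
and $\dist(x,\Sigma_x)\ge c\sqrt\eps\,r$. This bound and \eqref{sheet1} also hold with the two sheets interchanged.
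\end{lemma}

\begin{proof}
Let $\xi=|x'-y'|\le3r$. By Lemma~\ref{lem:surf}~ii), on $\Sigma_x$ we have
$$
x_3-y_3=w_+(r)+w_-(|y'|)=D\,(1+O(\xi/r))\qquad\text{and}\qquad x_3-y_3\asymp D .
$$
This gives the bound on the distance. Moreover $\nu(y)\,dS(y)=(\nabla w_-,1)\,dy'$ and $\nu(x)/|\nu_3(x)|=(\nabla w_+,-1)$, where both gradients are $O(D/r)$. As $D\le Cr$, both left hand sides are of the form
$$
\int_{r/2<|y'|<2r}\frac{D}{(D^2+\xi^2)^{\frac{3+\alpha}2}}\Big(1+O\Big(\frac{\xi+D}r\Big)\Big)\,dy' .
$$
The integral of the main term over $\R^2$ is $2\pi D^{-\alpha}/(1+\alpha)$, and its integral over $\{\xi\ge r/2\}$ is $O(Dr^{-1-\alpha})$. The error term contributes $O(D^{1-\alpha}/r)$. Both errors are $O(r^{-\alpha})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Put
$$
\beta:=\int_\R\frac{ds}{(1+s^2)^{\frac{3+\alpha}2}}=\frac\pi2+O(\eps),\qquad\gamma:=\frac{4\beta}{\pi(1+\alpha)}=1+O(\eps),
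$$
and
$$
J(t):=\frac{\gamma\eps}2\,|t|^{\eps-1}e^{-|t|}.
$$

i) The Fourier transform of $J$ is
$$
\hat J(\xi)=\gamma\,\Gamma(1+\eps)\operatorname{Re}\,(1+i\xi)^{-\eps}=\gamma\,\Gamma(1+\eps)\,(1+\xi^2)^{-\eps/2}\cos(\eps\arctan\xi).
$$
Hence $M:=1/\hat J-1$ satisfies $|M|+|M'|\le C\eps(1+|\xi|)^{1/4}$. We define $\kappa$ by $\hat\kappa=M/(1+i\xi)$. Then $\|\kappa\|_{L^1}\le C\|\hat\kappa\|_{H^1}\le C\eps$ and $\hat J\,(1+(1+i\xi)\hat\kappa)=1$. This gives $J*T\Psi=\Psi$ for test functions, and by approximation for all bounded Lipschitz functions.

\smallskip
ii) The continuity of $A(t)$ follows from that of $\cH(t)$ and from the weak$^*$ continuity of $\dot\theta$ with respect to the datum. We call a function of $t$ a \emph{remainder} if it is bounded by $C\eps$ and has Lipschitz constant at most $C$. Let $x$ and $y$ have coordinates $(t,0)$ and $(t+s,\va)$, with $|\va|\le\pi$. With $s_0=1/10$, we write $r^\alpha\cH=\cH_1+\cH_2$, where $\cH_1$ is the contribution of $|s|<s_0$ to \eqref{normH}.

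\smallskip
\emph{Step 1: $\cH_1-\cos\theta+J*\dot\theta$ is a remainder.} Let $r=r(t)$ and
$$
\lambda(s):=\frac{r(t+s)}r=\exp\int_0^s\sin\theta(t+\tau)\,d\tau .
$$
From \eqref{param} we get $dS(y)=r^2\lambda(s)^2ds\,d\va$ and
\begin{align*}
\frac{|x-y|^2}{r^2}&=\int_0^s\!\!\int_0^s\lambda(\tau)\lambda(\bar\tau)\cos\big(\theta(t+\tau)-\theta(t+\bar\tau)\big)\,d\tau\,d\bar\tau+2\lambda(s)(1-\cos\va),\\
\frac{(y-x)\cdot\nu(y)}r&=\int_0^s\lambda(\tau)\sin\big(\theta(t+\tau)-\theta(t+s)\big)\,d\tau+(1-\cos\va)\cos\theta(t+s).
\end{align*}
Let $\varrho=(s^2+\va^2)^{1/2}$. We denote by $O_*(\varrho^k)$ any function which is bounded by $C\varrho^k$ and has Lipschitz constant in $t$ at most $C\varrho^{k-1}$. Using only $|\dot\theta|\le4$, we see that $|x-y|\asymp r\varrho$ and
$$
\lambda=1+O_*(\varrho),\qquad\frac{|x-y|^2}{r^2\varrho^2}=1+O_*(\varrho),\qquad\frac{(y-x)\cdot\nu(y)}r=\Theta+\frac{\va^2}2\cos\theta(t)+O_*(\varrho^3),
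$$
where
$$
\Theta:=\int_0^s\big(\theta(t+\tau)-\theta(t+s)\big)\,d\tau=-\int_0^s\tau\,\dot\theta(t+\tau)\,d\tau=O_*(\varrho^2).
$$
Therefore
$$
\cH_1=\frac{2\eps}\pi\int_{-s_0}^{s_0}\int_{-\pi}^\pi\Big\{\Big(\Theta+\frac{\va^2}2\cos\theta(t)\Big)\varrho^{-3-\alpha}+O_*(\varrho^{-\alpha})\Big\}\,d\va\,ds .
$$
The last term gives a remainder, because $\iint\varrho^{-\alpha}\le C$ and $\iint\varrho^{-1-\alpha}\le C/\eps$. In polar coordinates, the coefficient of $\cos\theta(t)$ is found to be $s_0^\eps+O(\eps)=1+O(\eps)$. Finally, $\int_{-\pi}^\pi\varrho^{-3-\alpha}d\va=\beta|s|^{-2-\alpha}+O(1)$. Up to a remainder, the term containing $\Theta$ is thus, by Fubini's theorem,
$$
\frac{2\eps\beta}\pi\int_{-s_0}^{s_0}\frac{\Theta\,ds}{|s|^{2+\alpha}}=-(J_0*\dot\theta)(t),\qquad J_0(\tau):=\frac{\gamma\eps}2\big(|\tau|^{\eps-1}-s_0^{-1-\alpha}|\tau|\big)_+ .
$$
The singular parts of $J$ and $J_0$ cancel, and $\|J-J_0\|_{W^{1,1}(\R)}\le C\eps$. So $(J-J_0)*\dot\theta$ is a remainder, and Step~1 is complete.

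\smallskip
\emph{Step 2: location of the points with $|s|\ge s_0$.} If $x\in S_j^\pm$ and $4\delta_j\le r\le1/4$, let $\Sigma_x\subset S_j^\mp$ be as in Lemma~\ref{lem:sheets}. All its points have $|s|\ge\log4$. Otherwise let $\Sigma_x=\varnothing$. We claim that, for a small constant $c_1$,
\begin{equation}\label{farclaim}
|s|\ge s_0\quad\text{and}\quad y\notin\Sigma_x\qquad\Longrightarrow\qquad|x-y|\ge c_1r .
\end{equation}
Suppose that $|s|\ge s_0$ and $|x-y|<c_1r$. By \eqref{param}, the arc of the meridian between $t$ and $t+s$ has length at least $r/20$. Since the sheets have height $1+o(1)$, the points $x$ and $y$ lie on the same sheet or on adjacent ones. If they lie on the same sheet, the arc has length at most $2c_1r$ by monotonicity. If the arc crosses an equator, or if it crosses the $j$-th neck and $r<4\delta_j$, then $\cos\theta\ge1/10$ along it by Lemma~\ref{lem:surf}, and its length is at most $10c_1r$. These cases are impossible for small $c_1$. Hence the arc crosses the $j$-th neck and $r\ge4\delta_j$. As $|x_3-z_j|\le|x-y|<2c_1$, Lemma~\ref{lem:surf}~ii) forces $r\le1/4$. Then $y\in\Sigma_x$, which proves \eqref{farclaim}.

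\smallskip
\emph{Step 3: $|\cH_2+W|\le C\eps$ and $|\dot\cH_2|\le C$.} By \eqref{farclaim} and \eqref{area}, the points outside $\Sigma_x$ contribute $O(\eps)$ to $\cH_2$. If $\Sigma_x=\varnothing$, we also have $W=O(\eps)$. Otherwise $W=2\eps r/D$ and $c\le r/D\le C\eps^{-1/2}$, so that \eqref{sheet1} gives
$$
\cH_2=-\frac{4\eps}{1+\alpha}\Big(\frac rD\Big)^\alpha+O(\eps)=-W\,(1+O(\eps L))+O(\eps)=-W+O(\eps).
$$
When we differentiate $\cH_2$ in $t$, the factor $r^\alpha$ produces $O(|\cH_2|)$, and the moving boundary $|s|=s_0$ produces $O(\eps)$. The point $x$ moves with speed $r$, and its distance to the domain of integration is at least $c\sqrt\eps\,r$. By \eqref{area}, the remaining term is bounded by
$$
C\eps\,r^{1+\alpha}\int_{\Sigma\setminus B_{c\sqrt\eps r}(x)}\frac{dS(y)}{|x-y|^{3+\alpha}}\le C\eps\cdot\eps^{-\frac{1+\alpha}2}\le C .
$$
Steps 1 and 3 prove ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
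Let $\Phi(x)=|x|^{-1-\alpha}/(1+\alpha)$, so that
$$
\cH(x)=\frac{2\eps}\pi\int_\Sigma\nu(y)\cdot\nabla\Phi(x-y)\,dS(y).
$$
Let $\Sigma_j^+$ and $\Sigma_j^-$ be the parts of $\Sigma$ above and below the $j$-th neck, and let $\Gamma_j$ be the neck circle. For $U,U'\subset\Sigma$ we put
$$
Q(U,U'):=\int_U\int_{U'}\nu(x)\cdot\nu(y)\,\partial_3\Phi(x-y)\,dS(y)\,dS(x).
$$
We define
$$
P_j:=\int_{\Gamma_j}\int_\Sigma\nu(x)\cdot\nu(y)\,\Phi(x-y)\,dS(y)\,d\ell(x),\qquad Q_j:=Q(\Sigma_j^+,\Sigma_j^-),
$$
and
$$
F_j:=\frac2\pi\,(P_j+Q_j)-\frac{2\pi\delta_j^2}\eps .
$$
By \eqref{chordarc}, these integrals converge absolutely. Measuring $t$ from the $j$-th neck, dominated convergence shows that they are continuous functions of the datum.

\smallskip
\emph{Step 1: proof of \eqref{cons}.} We may replace $|x|^2$ by $|x|^2+\eta^2$ in $\Phi$ and let $\eta\to0$ at the end, again by \eqref{chordarc}. Let $S=S_j^+\cup S_{j+1}^-$. For fixed $y\in\Sigma$, the vector field
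$$
V(x):=\big(\nu(y)\cdot\nabla\Phi(x-y)\big)\,e_3-\partial_3\Phi(x-y)\,\nu(y)
$$
has zero divergence. Its vertical component involves only horizontal derivatives of $\Phi$. Since $\nu(x)$ is horizontal on $\Gamma_j$, the upward flux of $V$ through the disk bounded by $\Gamma_j$ is $\int_{\Gamma_j}\nu(x)\cdot\nu(y)\,\Phi(x-y)\,d\ell(x)$. We apply the divergence theorem in $E\cap\{z_j<x_3<z_{j+1}\}$ and integrate in $y$, to get
$$
\frac\pi{2\eps}\int_S\cH\,\nu_3\,dS=P_j-P_{j+1}+Q(S,\Sigma).
$$
As $Q$ is antisymmetric,
$$
Q(S,\Sigma)=Q(S,\Sigma_j^-)-Q(\Sigma_{j+1}^+,S)=Q_j-Q_{j+1}.
$$
Together with $\int_S\nu_3\,dS=\pi\delta_j^2-\pi\delta_{j+1}^2$, this gives \eqref{cons}.

\smallskip
\emph{Step 2: proof of \eqref{fluxas}.} By \eqref{area}, $\int_\Sigma\Phi(x-y)\,dS(y)\le C/\eps$. Hence
$$
|P_j|+\delta_j^2/\eps\le C\delta_j/\eps\le C/L=o(1).
$$
To evaluate $Q_j$, we fix $r_0\in(0,1/4]$ and split $\Sigma_j^+$ into
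$$
U_1=S_j^+\cap\{r<4\delta_j\},\qquad U_2=S_j^+\cap\{4\delta_j\le r\le r_0\},\qquad U_3=\Sigma_j^+\setminus(U_1\cup U_2).
$$

By \eqref{area}, the inner integral in $Q_j$ is bounded by $C(x_3-z_j)^{-\alpha}$. On $U_1$ we have $dS\le C\delta_j\,dx_3\,d\va$, by Lemma~\ref{lem:surf}~i). Thus
$$
|Q(U_1,\Sigma_j^-)|\le C\delta_j\int_0^1s^{-\alpha}\,ds=C\delta_j/\eps=o(1).
$$

For $x\in U_2$, the points of $\Sigma_j^-\setminus\Sigma_x$ are at distance at least $r/2$ from $x$, and contribute $O(r^{-\alpha})$ to the inner integral. On $U_2$ we also have $|\nu_3|\,dS=dx'$, $|\nu_3|\ge c$, and $D^{-\alpha}=(1+O(\eps L))/D$. By \eqref{sheet2} and Lemma~\ref{lem:surf}~iv),
\begin{align*}
Q(U_2,\Sigma_j^-)&=\pi^2(1+O(\eps L))\int_{4\delta_j}^{r_0}\frac{2r}D\,dr+O(r_0)\\
&=\pi^2\big(B(a_j)+L+2\log r_0\big)+O(r_0)+o(1).
\end{align*}

On $U_3\times\Sigma_j^-$ we have $x_3-y_3\ge cr_0^2$. There the kernel is continuous and bounded by $C(r_0)(1+x_3-y_3)^{-2-\alpha}$. Hence the pairs of points far from the $j$-th neck give a uniformly small contribution. By \eqref{area}, so do those close to the axis. Lemma~\ref{lem:surf}~iii) then shows that $Q(U_3,\Sigma_j^-)=Q^*(r_0)+o(1)$, where $Q^*(r_0)$ is the same integral for the chain of unit spheres and $\alpha=1$.

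Adding up, we have
$$
F_j-2\pi B(a_j)=2\pi(L+2\log r_0)+\frac2\pi\,Q^*(r_0)+O(r_0)+o(1).
$$
The first two terms on the right depend neither on $j$ nor on the datum. Since $r_0$ is arbitrary, the oscillation of $F_j-2\pi B(a_j)$ over all $j$ and all data tends to $0$ with $\eps$. This is \eqref{fluxas}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} F. Alcover, R. Bruera, \emph{Periodic Delaunay cylinders with constant anisotropic nonlocal mean curvature}, arXiv:2602.18219.

\bibitem{A62} A. D. Alexandrov, \emph{A characteristic property of spheres}, Ann. Mat. Pura Appl. 58 (1962).

\bibitem{Brock} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000).

\bibitem{Bru} R. Bruera, \emph{On the shape of minimizers for the periodic nonlocal perimeter in $\R^2$}, arXiv:2602.18215.

\bibitem{Cab} X. Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. 199 (2020).

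\bibitem{CCM} X. Cabr\'e, G. Csat\'o, A. Mas, \emph{Existence and symmetry of periodic nonlocal-CMC surfaces via variational methods}, J. Reine Angew. Math. 804 (2023).

\bibitem{CFSW} X. Cabr\'e, M. M. Fall, J. Sol\`a-Morales, T. Weth, \emph{Curves and surfaces with constant nonlocal mean curvature: meeting Alexandrov and Delaunay}, J. Reine Angew. Math. 745 (2018).

\bibitem{CFW1} X. Cabr\'e, M. M. Fall, T. Weth, \emph{Delaunay hypersurfaces with constant nonlocal mean curvature}, J. Math. Pures Appl. 110 (2018).

\bibitem{CFW2} X. Cabr\'e, M. M. Fall, T. Weth, \emph{Near-sphere lattices with constant nonlocal mean curvature}, Math. Ann. 370 (2018).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. 218 (2019).

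\bibitem{CFMN} G. Ciraolo, A. Figalli, F. Maggi, M. Novaga, \emph{Rigidity and sharp stability estimates for hypersurfaces with constant and almost-constant nonlocal mean curvature}, J. Reine Angew. Math. 741 (2018).

\bibitem{CT} M. Cozzi, J. Thompson, \emph{A half-space theorem for nonlocal minimal surfaces}, arXiv:2604.27628.

\bibitem{DDDV} J. D\'avila, M. del Pino, S. Dipierro, E. Valdinoci, \emph{Nonlocal Delaunay surfaces}, Nonlinear Anal. 137 (2016).

\bibitem{DDW} J. D\'avila, M. del Pino, J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018).

\bibitem{Del} C. Delaunay, \emph{Sur la surface de r\'evolution dont la courbure moyenne est constante}, J. Math. Pures Appl. 6 (1841).

\bibitem{JL} D. D. Joseph, T. S. Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal. 49 (1973).

\bibitem{Kap} N. Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. 131 (1990).

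\bibitem{KKS} N. Korevaar, R. Kusner, B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. 30 (1989).

\bibitem{KT} M. Kwa\'snicki, J. Thompson, \emph{Volumetric density estimates for nonlocal minimal surfaces}, arXiv:2605.02176.

\bibitem{Meeks} W. H. Meeks III, \emph{The topology and geometry of embedded surfaces of constant mean curvature}, J. Differential Geom. 27 (1988).

\bibitem{MNT} I. A. Minlend, A. Niang, E. A. Thiam, \emph{Multiply-periodic hypersurfaces with constant nonlocal mean curvature}, ESAIM Control Optim. Calc. Var. 26 (2020).

\end{thebibliography}

\end{document}
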